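\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem*{cor1}{Corollary 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\QQ}_\ell}
\newcommand{\Fp}{\overline{\FF}_p}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\mfr}{\mathfrak{m}}
\newcommand{\nfr}{\mathfrak{n}}
\newcommand{\pfr}{\mathfrak{p}}
\newcommand{\qfr}{\mathfrak{q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
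\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Symmetric differentials and $\ell$-adic representations of the geometric fundamental group in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth projective variety over $\Fp$ carries a nonzero symmetric differential as soon as its fundamental group has an $\ell$-adic representation with infinite image, for some $\ell\neq 2,p$. The representation is arbitrary: it need not come from geometry or descend to a finite field. The same holds for tame representations of open varieties and logarithmic differentials. This is an analogue in characteristic $p$ of a theorem of Brunebarbe, Klingler and Totaro.
\end{abstract}

\section*{Introduction}

A smooth projective variety with nonzero first Betti number has a nonzero $1$-form. Esnault asked for a non-abelian version of this fact: does an infinite fundamental group force a nonzero section of $\Sym^m\Omega^1$ for some $m\geq 1$? Over the complex numbers, Brunebarbe, Klingler and Totaro showed in \cite{BKT} that it does when the group has a linear representation with infinite image. Logarithmic versions were obtained in \cite{Br} and \cite{BDDM}. These proofs use harmonic maps and the curvature of period domains.
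\medskip

In characteristic $p$ neither tool is available, and the positivity which they provide can fail, as Moret-Bailly's pencils of abelian surfaces show (\cite{MB}). If the variety lifts to characteristic zero, one can apply \cite{BKT} and semicontinuity. If the representation is virtually solvable, one can use the Albanese map of a finite cover. We know of no general result beyond these cases. In this paper we settle the question for $\ell$-adic representations of varieties over $\Fp$, with $\ell$ odd.

\begin{thm1}
Let $X$ be a smooth projective connected variety over $\Fp$, and let $D$ be a strict normal crossings divisor, possibly empty. Let $\ell\neq 2,p$ be a prime. Assume that there is a continuous representation
$$\rho\colon\pi_1(X\setminus D)\to\GL_n(\Ql)$$
which is tame along $D$ and has infinite image. Then for some $m\geq 1$ one has
$$H^0\bigl(X,\Sym^m\Omega^1_X(\log D)\bigr)\neq 0.$$
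\end{thm1}

The hypothesis concerns only the geometric fundamental group. It can therefore be carried along a family, although the action of Frobenius changes from one fiber to another:

\begin{cor1}
Let $\ell$ be an odd prime. Let $\mathcal X\to S$ be a smooth projective morphism with geometrically connected fibers, where $S$ is a connected noetherian $\ZZ[1/\ell]$-scheme. Assume that the pro-$\ell$ fundamental group of one geometric fiber has a continuous $\Ql$-representation with infinite image. Then for every prime $p$, every fiber over an $\Fp$-point of $S$ has a nonzero symmetric differential.
\end{cor1}

The proof of Theorem 1 has two independent parts. The first one produces symmetric differentials from $p$-adic objects.

\begin{thm2}
Let $X_0$ be a smooth projective geometrically connected variety over a finite field, with a strict normal crossings divisor $D_0$. Let $M$ be a convergent logarithmic $F$-isocrystal with nilpotent residues. If some residue of $M$ is nonzero, or if its Newton polygon is not constant, then $\Sym^m\Omega^1_{X_0}(\log D_0)$ has a nonzero section for some $m\geq 1$.
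\end{thm2}

We consider the leading term of the Taylor series of $M$ on polydiscs whose radius tends to $1$. It is a matrix of symmetric differentials, with poles bounded independently of the radius. On a finite cover, Frobenius raises the entries of this matrix to a power, so they have no poles at all. We then take a norm.

The relation between Frobenius and the growth of Taylor series goes back to Dwork and was developed by Chiarellotto and Tsuzuki in \cite{CT}. Using Frobenius to reduce a structure group to a finite one is the method by which Hasse invariants are constructed on Ekedahl--Oort strata (\cite{Oo}, \cite{Kos}). The closest earlier result on Newton polygons is Tsuzuki's theorem that they are constant on abelian varieties (\cite{Ts}).

Through crystalline companions, Theorem 2 applies to \emph{arithmetic} representations, that is, to semisimple ones which are fixed by a power of Frobenius. Most representations are not of this kind: a curve of genus at least $2$ has uncountably many irreducible ones, and only countably many of them are arithmetic. The second part removes this restriction.

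\begin{thm3}
Let $U$ be a smooth connected variety over $\Fp$, let $\ell\neq 2,p$, and let $\Pi$ be the maximal pro-$\ell$ quotient of $\pi_1(U)$. Assume that
\begin{enumerate}
\item[(i)] every open normal subgroup of $\Pi$ has finite abelianization;
\item[(ii)] every arithmetic $\Ql$-representation of $\Pi$ has finite image.
\end{enumerate}
Then every continuous $\Ql$-representation of $\Pi$ has finite image.
\end{thm3}

Esnault and Kerz conjectured in \cite{EK} that arithmetic points are dense in deformation spaces. For a formally smooth deformation space, de Jong found such points in \cite{dJ} by counting equations. In dimension at least $2$ the deformation spaces can be singular. We show that the count can still be made on a suitable birational model, and this gives an arithmetic point on every component of characteristic zero.

Section 1 collects the results which we use on covers and companions. Theorem 3 is proved in Section 2, and Theorem 2 in Section 3. The last section contains the proofs of Theorem 1 and Corollary 1, and lists the cases which remain open.

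\section{Local systems and their companions}

\subsection{Pairs and tame covers}

A \emph{pair} $(X,D)$ is a smooth projective connected variety over $\Fp$ with a strict normal crossings divisor. We put $U:=X\setminus D$, fix a prime $\ell\neq p$, and denote by $\Pi$ the maximal pro-$\ell$ quotient of $\pi_1(U)$. We will study the condition
\begin{equation}\label{star}
H^0\bigl(X,\Sym^m\Omega^1_X(\log D)\bigr)=0\quad\text{for all }m\geq 1.\tag{$*$}
\end{equation}

\begin{lemma}\label{cover}
Let $U'\to U$ be a connected finite \'etale Galois cover, tame along $D$. Then $U'=X'\setminus D'$ for a pair $(X',D')$, which satisfies \eqref{star} if $(X,D)$ does.
\end{lemma}

\begin{proof}
By Abhyankar's lemma, the normalization of $X$ in $U'$ is Kummer \'etale over $(X,D)$. A projective toroidal resolution (\cite{Ni}) gives $(X',D')$. Outside a subset of codimension $\geq 2$ of $X$, the map $X'\to X$ is finite and $\Omega^1_{X'}(\log D')$ is the pullback of $\Omega^1_X(\log D)$. Given a nonzero logarithmic symmetric differential on $X'$, the product of its Galois conjugates is nonzero and descends to this open set. It extends to $X$ by normality.
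\end{proof}

\begin{lemma}\label{fab}
If \eqref{star} holds, every open normal subgroup of $\Pi$ has finite abelianization.
\end{lemma}

\begin{proof}
By Lemma \ref{cover} it suffices to treat $\Pi$ itself. The group $\Ocal(U)^\times/\Fp^\times$ is free of finite rank. If it were nonzero, some unit $f$ would not be a $p$-th power, and $df/f$ would contradict \eqref{star}. By Igusa's inequality, the Picard variety of $X$ has dimension at most $h^0(\Omega^1_X)=0$. Hence $\Pic(U)$ is finitely generated. The Kummer sequence gives $H^1(U,\mu_{\ell^a})=\Pic(U)[\ell^a]$, whose order is bounded independently of $a$.
\end{proof}

\subsection{$F$-isocrystals}\label{conv}

Let $(X_0,D_0)$ be a model of $(X,D)$ over $\FF_q$. Let $O$ be the ring of integers of a finite extension of $\QQ_p$ with residue field $\FF_q$, and let $\pi$ be a uniformizer. Our isocrystals have coefficients in $O[1/p]$, and Frobenius structures are relative to the $q$-power map. An $F$-isocrystal with coefficients in $\overline{\QQ}_p$ takes this form after enlarging $\FF_q$.

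A \emph{chart} is a $\pi$-adically complete smooth $O$-algebra $A$ with \'etale coordinates $t_1,\dots,t_d$, such that $\Spec(A/\pi)$ is an open subset of $X_0$ on which $D_0$ has equation $t_1\cdots t_e=0$, for some $e\geq 0$. On a chart, a logarithmic isocrystal is a finite projective $A[1/p]$-module with an integrable logarithmic connection.

A convergent logarithmic $F$-isocrystal with zero residues is a convergent $F$-isocrystal on $X_0$ (see \cite{Ke1} \S\S5--6). A convergent $F$-isocrystal with constant Newton polygon has a filtration by convergent sub-$F$-isocrystals with isoclinic quotients (\cite{Ka}, \cite{Ke5} \S4).

\subsection{Arithmetic representations}

Choose a model $U_0$ of $U$ over $\FF_q$ with a rational point. Frobenius then acts on $\pi_1(U)$ and on $\Pi$ by an automorphism $\Phi$. A continuous representation $\rho$ is \emph{arithmetic} if it is semisimple and $\rho\circ\Phi^a\simeq\rho$ for some $a\geq 1$. Its irreducible constituents are again arithmetic.

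After enlarging $\FF_q$, an irreducible arithmetic $\Ql$-representation extends to a lisse sheaf on $U_0$ whose determinant has finite order (\cite{De1} 1.3.4 and 1.3.14). We use the following known facts about such sheaves.

\begin{theorem}\label{comp}
Let $\Lcal_0$ be a geometrically irreducible lisse $\Ql$-sheaf on $U_0$ whose determinant has finite order.
\begin{enumerate}
\item[(i)] The characteristic polynomials of Frobenius at closed points have coefficients in one number field $Q$. Their roots have absolute value $1$ at every place which does not divide $p$, including the archimedean ones.
\item[(ii)] For each $\iota\colon Q\to\overline{\QQ}_p$, there is an overconvergent $F$-isocrystal $M_\iota$ on $U_0$ with these characteristic polynomials. It is irreducible on every smooth curve on which $\Lcal_0$ is irreducible.
\item[(iii)] If $\Lcal_0$ has unipotent local monodromy on every curve, then $M_\iota$ extends to a convergent logarithmic $F$-isocrystal on $(X_0,D_0)$ with nilpotent residues.
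\end{enumerate}
\end{theorem}

\begin{proof}
For (i), see \cite{La} VII.6--7 and \cite{De2}. For curves, (ii) is Abe's theorem \cite{Ab}. Existence in higher dimension is the main theorem of Kedlaya's preprint \cite{Ke4}. For (iii), unipotence passes to companions on curves and can be tested on curves (\cite{Ke3}, \cite{Sh}), and the extension is given by \cite{Ke1} Theorem 6.4.5.
\end{proof}

The next statement was conjectured by de Jong in \cite{dJ} and proved by Gaitsgory in \cite{Ga}. It is the only reason for the assumption $\ell\neq 2$.

\begin{theorem}\label{dejong}
Let $U_0$ be a normal geometrically connected variety over $\FF_q$, and let $E$ be a local field of characteristic $\ell\neq 2,p$. Every continuous representation $\pi_1(U_0)\to\GL_n(E)$ has finite image on the geometric fundamental group.
\end{theorem}

\section{Periodic points of deformation spaces}

\subsection{Automorphisms close to the identity}

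Let $\Lambda$ be the ring of integers of a finite extension of $\QQ_\ell$.

\begin{proposition}\label{closing}
Let $(R,\mfr)$ be a complete noetherian local domain which contains $\Lambda$ and has the same residue field. There is an integer $c$ with the following property. If $\phi$ is a $\Lambda$-algebra automorphism of $R$ which is the identity modulo $\mfr^c$, then the ideal $I:=(\phi(a)-a\ ;\ a\in R)$ satisfies
$$\dim R/I\geq 1.$$
\end{proposition}

\begin{proof}
Write $\dim R=d+1$. Choose $f_1,\dots,f_d\in\mfr$ such that $R$ is finite over the power series ring $R_0:=\Lambda[[f_1,\dots,f_d]]$. Let $g_1,\dots,g_s$ generate $R$ as an $R_0$-module, and let $P_j\in R_0[Y]$ be the minimal polynomial of $g_j$. Since $R$ has characteristic zero, $h_j:=P_j'(g_j)$ is nonzero. Put $h:=h_1\cdots h_s$.

Choose a $\ZZ$-valued valuation $w$ of the fraction field of $R$ whose ring dominates $R$, and take $c>2w(h)$. For $\phi$ as in the statement, the elements
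$$y_i:=\frac{\phi(f_i)-f_i}{h^2},\qquad z_j:=\frac{\phi(g_j)-g_j}{h}$$
have positive valuation. Hence $\nfr:=(\mfr,y,z)$ is a proper ideal of $\tilde R:=R[y,z]$. It is maximal, with the same residue field as $R$. As $R$ is universally catenary and $\tilde R$ is birational to $R$, the dimension formula gives $\dim\tilde R_\nfr=d+1$.

For $a\in R_0$, the difference $\phi(a)-a$ lies in the ideal of $R$ generated by the $\phi(f_i)-f_i=h^2y_i$. This is clear for polynomials, and it follows for power series because ideals are closed. Applying $\phi$ to the equation $P_j(g_j)=0$, we get $P_j(\phi(g_j))\in h^2\sum_i Ry_i$. On the other hand,
$$P_j(\phi(g_j))=P_j(g_j+hz_j)=h_jhz_j+h^2z_j^2r_j\quad\text{with }r_j\in R.$$
Division by $h_jh$ gives
$$z_j\Bigl(1+\frac{h}{h_j}r_jz_j\Bigr)\in\sum_i Ry_i.$$
The factor in parentheses is a unit of $\tilde R_\nfr$. So the ideal $(y,z)$ of $\tilde R_\nfr$ is generated by the $d$ elements $y_i$, and $\tilde R_\nfr/(y,z)$ has dimension at least $1$ by Krull's theorem.

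This ring is a quotient of $R$ in which all $\phi(f_i)-f_i$ and $\phi(g_j)-g_j$ vanish. These elements generate $I$, so it is a quotient of $R/I$.
\end{proof}

\subsection{Reduction to arithmetic representations}

Let $U$ and $\Pi$ be as in Theorem 3. The group $\Pi$ is topologically finitely generated, because $H^1(U,\FF_\ell)$ is finite. Let $R$ be the universal deformation ring over $\Lambda$ of the trivial $n$-dimensional determinant of $\Pi$, in the sense of Chenevier. Every $g\in\Pi$ has a characteristic polynomial $\chi_g\in R[Y]$. We need three facts (\cite{Ch} Theorem 2.12 and \S3.1, \cite{WE} Proposition 3.6):
\begin{enumerate}
\item[(a)] $R$ is a complete noetherian local $\Lambda$-algebra, topologically generated by the coefficients of the $\chi_g$.
\item[(b)] The universal determinant factors through an $R$-algebra $B$, finite as an $R$-module, in which every element satisfies its characteristic polynomial. The map $\Pi\to B^\times$ is continuous and its image spans $B$.
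\item[(c)] Over an algebraically closed field, a determinant comes from a unique semisimple representation.
\end{enumerate}

\begin{proof}[Proof of Theorem 3]
Let $\rho$ be a continuous representation of $\Pi$. We may assume that it takes values in $\GL_n(\Lambda)$. Its reduction is unipotent since $\Pi$ is pro-$\ell$, so $\rho$ defines a map $R\to\Lambda$. Let $\qfr$ be a minimal prime of $R$ contained in the kernel.

The automorphism $\Phi$ acts on $R$, and a power of it preserves $\qfr$. The quotients of $R/\qfr$ by powers of its maximal ideal are finite, so Proposition \ref{closing} applies to a further power $\Phi^a$. We obtain a prime $\pfr\supset\qfr$ such that
$$\dim R/\pfr=1\qquad\text{and}\qquad\chi_{\Phi^a(g)}\equiv\chi_g \bmod\pfr\quad\text{for all }g\in\Pi.$$
The fraction field of $R/\pfr$ is a local field. By (b) and (c), the prime $\pfr$ defines a continuous semisimple representation $\rho_\pfr$ over a finite extension $E$ of this field, and $\rho_\pfr\circ\Phi^a\simeq\rho_\pfr$. We may assume that its constituents are absolutely irreducible.

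\emph{The field $E$ has characteristic zero.} Suppose that it has characteristic $\ell$, and let $\rho'$ be a constituent of $\rho_\pfr$. For some $b\geq 1$ there is a matrix $\gamma$ with $\gamma\rho'\gamma^{-1}=\rho'\circ\Phi^b$. After enlarging $E$ we may assume that $\det\gamma=1$. Since $\gamma$ normalizes the order spanned by $\rho'(\Pi)$, it lies in a compact group. So $\rho'$ extends continuously to $\Pi\rtimes\widehat\ZZ$, where the generator acts by $\Phi^b$. By Theorem \ref{dejong}, $\rho'$ has finite image. Hence the coefficients of all $\chi_g$ modulo $\pfr$ lie in the finite field of constants of $E$. By (a), $R/\pfr$ is finite, which is a contradiction.

Thus $\rho_\pfr$ is an arithmetic $\Ql$-representation. By (ii), its kernel $H$ is open.

\emph{The group $H$ acts trivially near $\pfr$.} Let $J\subset B$ be the two-sided ideal generated by the $g-1$ for $g\in H$. The map $g\mapsto g-1$ is a continuous homomorphism $H\to J/J^2$, and its image generates $J/J^2$ as a bimodule. By (i), $J/J^2$ is killed by a power of $\ell$. Since $\ell\notin\pfr$, we have $J_\pfr=J_\pfr^2$.

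The representation $\rho_\pfr$ kills $J$, so every element of $J_\pfr$ has characteristic polynomial $Y^n$ modulo $\pfr$. By (b), the image of $J_\pfr$ in the finite-dimensional algebra $B_\pfr/\pfr B_\pfr$ is a nil ideal, hence nilpotent. For large $N$ we get $J_\pfr=J_\pfr^{N+1}\subset\pfr J_\pfr$, and so $J_\pfr=0$ by Nakayama's lemma.

It follows that $\chi_g=(Y-1)^n$ over $R_\pfr$ for all $g\in H$. As $\qfr\subset\pfr$, the same holds over $R/\qfr$. Therefore $\rho(H)$ consists of unipotent matrices, and by Kolchin's theorem we may assume that they are upper triangular. If $\rho(H)$ were nontrivial, the first nonzero superdiagonal would give a nonzero continuous homomorphism from $H$ to a $\QQ_\ell$-vector space, contradicting (i). So $\rho$ factors through the finite group $\Pi/H$.
\end{proof}

\section{Symmetric differentials attached to $F$-isocrystals}

In this section we prove Theorem 2. We keep the notation of \ref{conv}.

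\subsection{The Taylor series at the generic point}

Let $K$ be the function field of $X_0$. Fix a chart $A$ which does not meet $D_0$. Let $\Ocal$ be the completion of $A_{(\pi)}$. It is a discrete valuation ring with residue field $K$. We denote by $\Ecal$ its fraction field and by $v$ the valuation with $v(\pi)=1$.

Let $\tau\colon\Ocal\to\Ocal[[\xi]]=\Ocal[[\xi_1,\dots,\xi_d]]$ be the Taylor homomorphism, so that $\tau(t_i)=t_i+\xi_i$. Let $\sigma$ be the $O$-linear lift of Frobenius with $\sigma(t_i)=t_i^q$. We extend it by $\sigma(\xi_i):=(t_i+\xi_i)^q-t_i^q$, so that it commutes with $\tau$. We identify $K[\xi]$ with $\Sym^\bullet\Omega^1_K$ by $\xi_i\mapsto dt_i$.

The $F$-isocrystal $M$ gives an $\Ecal$-vector space $M_\Ecal$ of dimension $r$, with a connection $\nabla$ and a horizontal $\sigma$-linear map $\varphi$. Put
$$\varepsilon(x):=\sum_\nu\frac{\nabla^\nu(x)}{\nu!}\,\xi^\nu\qquad(x\in M_\Ecal).$$
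This map is $\tau$-linear. If $F$ and $T$ are the matrices of $\varphi$ and $\varepsilon$ in a basis, horizontality means that
\begin{equation}\label{hor}
T\,\tau(F)=F\,\sigma(T).
\end{equation}
We say that $M$ is \emph{bounded} if $T$ has entries in $\Ocal[[\xi]][1/p]$. This does not depend on the basis.

We replace $\varphi$, $\sigma$ and $q$ by a common power, so that the slopes of $M_\Ecal$ with respect to $v$ are integers.

\begin{lemma}\label{basis}
There is a basis in which $F=V\Delta$, where $\Delta=\mathrm{diag}(\pi^{a_1},\dots,\pi^{a_r})$ and $V\in\GL_r(\Ocal)$, and where the reduction $\bar V$ satisfies $\bar V_{ij}=0$ for $a_i\neq a_j$.
\end{lemma}

\begin{proof}
By \cite{Ke2} \S14.4, $M_\Ecal$ has a $\varphi$-stable filtration with isoclinic quotients, and a quotient of slope $a$ has a basis in which $\pi^{-a}\varphi$ is invertible over $\Ocal$. Lifting these bases makes $F$ block upper triangular. Multiply the vectors of the $j$-th block by $\pi^{jN}$. For large $N$, the off-diagonal blocks of $F\Delta^{-1}$ become divisible by $\pi$.
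\end{proof}

We fix such a basis, and denote by $L$ the $\Ocal$-lattice which it spans.

\subsection{Initial forms}

Let $f=\sum f_\nu\xi^\nu\neq 0$ be a series over $\Ecal$ which converges on the open unit polydisc. The entries of $T$ converge there, because $M$ is convergent. For an irrational number $s>0$, put
$$v_s(f):=\min_\nu\bigl(v(f_\nu)+s|\nu|\bigr).$$
All terms which attain the minimum have the same degree $N$ and the same valuation $c$. We define
$$\ini_s(f):=\sum_{|\nu|=N}\overline{\pi^{-c}f_\nu}\,\xi^\nu\in\Sym^N\Omega^1_K.$$
The same definitions apply to series with matrix coefficients. Thus the entries of a matrix which do not attain the minimum contribute $0$ to its initial form.

We have $\sigma(\xi_i)\equiv\xi_i^q$ modulo $\pi$. Hence, for $qs<1$,
\begin{equation}\label{frob}
v_s(\sigma f)=v_{qs}(f),\qquad\ini_s(\sigma f)=\ini_{qs}(f)^q.
\end{equation}
Fix an irrational $s_0\in(0,1)$ and set
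$$s_n:=s_0/q^n,\qquad b_n:=-v_{s_n}(T),\qquad T_n:=\ini_{s_n}(T).$$
For a matrix $Z$, we write $Z^{(q)}$ for the matrix of $q$-th powers of its entries.

\begin{lemma}\label{period}
For all sufficiently large $n$, one has $T_{n+1}=\bar V\,T_n^{(q)}\,\bar V^{-1}$.
\end{lemma}

\begin{proof}
Put $T':=\Delta\sigma(T)\Delta^{-1}$. By \eqref{hor}, $T=VT'\tau(V)^{-1}$. Both $V$ and $\tau(V)$ lie in $\GL_r(\Ocal[[\xi]])$ and have initial form $\bar V$. Hence
\begin{equation}\label{conj}
b_{n+1}=-v_{s_{n+1}}(T'),\qquad T_{n+1}=\bar V\,\ini_{s_{n+1}}(T')\,\bar V^{-1}.
\end{equation}
Call $a_j-a_i$ the \emph{weight} of the position $(i,j)$. By \eqref{frob},
\begin{equation}\label{shift}
-v_{s_{n+1}}(T'_{ij})=-v_{s_n}(T_{ij})+(a_j-a_i).
\end{equation}
Let $W_n$ be the set of weights of the nonzero entries of $T_n$. Conjugation by $\bar V$ preserves the grading by weights, so $W_{n+1}$ is also the set of weights occurring in $\ini_{s_{n+1}}(T')$.

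If $\delta\in W_n$, then \eqref{shift} gives $b_{n+1}\geq b_n+\delta$. If $\delta\in W_{n+1}$, it gives $b_{n+1}\leq b_n+\delta$. Thus
$$\max W_n\leq b_{n+1}-b_n\leq\min W_{n+1}.$$
There are only finitely many weights. So there is $\mu$ such that $W_n=\{\mu\}$ and $b_{n+1}-b_n=\mu$ for all large $n$.

For such $n$, only positions of weight $\mu$ occur in $T_n$ and in $\ini_{s_{n+1}}(T')$. By \eqref{shift}, a position of weight $\mu$ occurs in one of them if and only if it occurs in the other. Then \eqref{frob} gives $\ini_{s_{n+1}}(T')=T_n^{(q)}$, and we conclude by \eqref{conj}.
\end{proof}

\subsection{Construction}

Let $A'$ be any chart, with coordinates $t'_i$, and let $M'$ be the value of $M$ on it. Two smooth lifts of an affine open set are isomorphic. We may therefore identify $\Ocal$ with the completion of $A'_{(\pi)}$, and $M_\Ecal$ with $M'\otimes\Ecal$, compatibly with the connections. Put
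$$\xi'_i:=\tau(t'_i)/t'_i-1\quad(i\leq e),\qquad\xi'_i:=\tau(t'_i)-t'_i\quad(i>e).$$
Then $\Ocal[[\xi]]=\Ocal[[\xi']]$, and the linear terms of the $\xi'_i$ reduce to a basis of $\Omega^1_{X_0}(\log D_0)$ on the chart. The map $\varepsilon$ does not depend on the coordinates. In the new ones it reads
$$\varepsilon(x)=\sum_\nu\nabla^{[\nu]}(x)\,\xi'^{\nu},\qquad
\nabla^{[\nu]}:=\prod_{i\leq e}\binom{t'_i\nabla'_i}{\nu_i}\prod_{i>e}\frac{(\nabla'_i)^{\nu_i}}{\nu_i!}.$$
The operators $\nabla^{[\nu]}$ preserve $M'$.

Put $L':=M'\cap L$. This is a finitely generated $A'$-module, because $M'$ is a direct summand of a free module and $A'[1/p]\cap\Ocal=A'$. The completion of $L'_{(\pi)}$ is $L$. So the image $\bar L'$ of $L'$ in $\bar L:=L/\pi L$ is a finitely generated $A'/\pi$-module which spans $\bar L$ over $K$.

Let $w$ be the valuation of $K$ attached to a prime divisor of $X_0$. We extend it to $\Sym^\bullet\Omega^1_K$, and to matrices, by taking the minimum over the coefficients in a local basis of $\Omega^1_{X_0}(\log D_0)$.

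\begin{lemma}\label{poles}
The numbers $w(T_n)$ are bounded below independently of $n$.
\end{lemma}

\begin{proof}
Choose a chart $A'$ which meets the divisor. Let $N$ and $c$ be the degree and the valuation of the terms defining $T_n$. The coefficients of $T$ have valuation $\geq c$ in degree $N$, and $>c$ in degrees $<N$. So $\pi^{-c}\varepsilon$ maps $L$ to $L[[\xi]]/(\xi)^{N+1}$, and its reduction modulo $\pi$ is the linear map
$$T_n\colon\bar L\to\bar L\otimes\Sym^N\Omega^1_K.$$
For $x\in L'$, the coefficients of $\pi^{-c}\varepsilon(x)$ of degree $\leq N$ in the variables $\xi'$ therefore lie in $M'\cap L=L'$. This shows that
$$T_n(\bar L')\subset\bar L'\otimes\Sym^N\Omega^1_{X_0}(\log D_0).$$
The localization of $\bar L'$ at $w$ is a lattice in $\bar L$ which does not depend on $n$. In a basis of this lattice, all $T_n$ are integral at $w$.
\end{proof}

\begin{proposition}\label{unbounded}
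If $M$ is not bounded, then $\Sym^m\Omega^1_{X_0}(\log D_0)$ has a nonzero section for some $m\geq 1$.
\end{proposition}

\begin{proof}
By assumption $b_n\to\infty$. Choose $n_0$ such that $b_{n_0}>0$ and Lemma \ref{period} holds for $n\geq n_0$. The constant term of $T$ is the identity, so $T_{n_0}$ has degree $N\geq 1$.

By Lang's theorem, there are a finite Galois extension $K'/K$ and $g\in\GL_r(K')$ with $\bar Vg^{(q)}=g$. Lemma \ref{period} becomes
$$g^{-1}T_{n+1}\,g=(g^{-1}T_n\,g)^{(q)}.$$
Let $P\in K'\otimes_K\Sym^N\Omega^1_K$ be a nonzero entry of $g^{-1}T_{n_0}g$. Then $P^{q^j}$ is an entry of $g^{-1}T_{n_0+j}\,g$ for all $j\geq 0$.

Let $w$ be attached to a prime divisor of $X_0$, and let $w'$ be any extension of $w$ to $K'$. By Lemma \ref{poles}, the numbers $q^jw'(P)=w'(P^{q^j})$ are bounded below. Hence $w'(P)\geq 0$. The product of the Galois conjugates of $P$ is a nonzero element of $\Sym^m\Omega^1_K$, with $m=N[K':K]$, and it is integral at every $w$. Since $X_0$ is normal, it is a global section of $\Sym^m\Omega^1_{X_0}(\log D_0)$.
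\end{proof}

\subsection{The bounded case}

The following proposition completes the proof of Theorem 2.

\begin{proposition}\label{bounded}
If $M$ is bounded, then its residues vanish and its Newton polygon is constant.
\end{proposition}

\begin{proof}
By assumption there is an integer $a$ with $\varepsilon(L)\subset\pi^{-a}L[[\xi]]$. So on every chart
\begin{equation}\label{bd}
\nabla^{[\nu]}(L')\subset\pi^{-a}L'\quad\text{for all }\nu.
\end{equation}
Let $\theta$ be the residue along a component $t'_1=0$ of $D_0$. It is a nilpotent endomorphism of $M'/t'_1M'$. If $\theta\neq 0$, there is an $x$ in the image of $L'$ with $\theta x\neq 0$ and $\theta^2x=0$. Then $\binom{\theta}{j}x=\pm\theta x/j$ for all $j\geq 1$. These elements do not lie in a finitely generated $A'/t'_1$-module, which contradicts \eqref{bd}. Hence the residues vanish, and $M$ is a convergent $F$-isocrystal on $X_0$. Boundedness concerns only the generic point, so \eqref{bd} now also holds for the charts of $(X_0,\emptyset)$.

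Let $z$ be a closed point of such a chart, with residue field $\kappa$. The completion of $A'$ at $z$ is $\hat A=O'[[u_1,\dots,u_d]]$, where $O'$ is unramified over $O$ and $u_i-t'_i\in O'$. For $x\in L'$, the series
$$\sum_\nu(-u)^\nu\,\nabla^{[\nu]}(x)$$
converges in $M'\otimes\hat A$ by \eqref{bd}. Its sum is horizontal and congruent to $x$ modulo $(u)$. The quotient of $M'\otimes\hat A$ by the span of these sections is a finitely generated $\hat A[1/p]$-module with connection, hence projective. It vanishes at $u=0$, so it is zero.

Thus $M'\otimes\hat A$ has a horizontal basis. In this basis the matrix of Frobenius has entries in $O'[1/p]$. So the Newton polygons at the closed point and at the generic point of $\Spec\kappa[[u]]$ agree. These are the Newton polygons of $M$ at $z$ and at the generic point of $X_0$.
\end{proof}

\section{Consequences}

\subsection{Finiteness of arithmetic representations}

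The last step of the next proof, from unit-root companions to finite monodromy, is the argument used by Koshikawa in \cite{Ksh}.

\begin{proposition}\label{arith}
Let $(X,D)$ be a pair satisfying \eqref{star}, and let $\ell\neq p$. Every arithmetic $\Ql$-representation $\rho$ of $\pi_1(U)$ which is tame along $D$ has finite image.
\end{proposition}

\begin{proof}
Choose a stable lattice. By Lemma \ref{cover}, we may pass to a Galois cover and assume that $\rho$ is trivial modulo $\ell^2$. The restricted representation is still arithmetic. Replacing it by a constituent, we may assume that it is irreducible. Its image $G$ is a finitely generated pro-$\ell$ group. Extend $\rho$ to a lisse sheaf $\Lcal_0$ on $U_0$ whose determinant has finite order.

On any curve, the local monodromy of $\Lcal_0$ is quasi-unipotent by Grothendieck's theorem. Its eigenvalues are roots of unity congruent to $1$ modulo $\ell^2$, so it is unipotent. By Theorem \ref{comp}, each companion $M_\iota$ extends to a logarithmic $F$-isocrystal with nilpotent residues. We enlarge $\FF_q$ so that all of them have the form described in \ref{conv}. By Theorem 2, each $M_\iota$ is a convergent $F$-isocrystal on $X_0$ with constant Newton polygon.

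By Bertini's theorem, there is a smooth projective curve $C\subset X$, transversal to $D$, over which the cover of $U$ defined by the Frattini quotient of $G$ remains connected. Then $\pi_1(C\setminus D)$ surjects onto $G$. We may assume that $C$ has a model $C_0$ over $\FF_q$. Since $C_0$ is proper, the steps of the slope filtration of $M_\iota|_{C_0}$ are overconvergent on $C_0\setminus D_0$, where $M_\iota$ is irreducible. So $M_\iota$ is isoclinic. Its slope is $0$, because its determinant has finite order.

This holds for every $\iota$. Together with Theorem \ref{comp}(i), it shows that the Frobenius eigenvalues of $\Lcal_0$ have absolute value $1$ at all places. They are therefore roots of unity, of bounded degree over $\QQ$. By Chebotarev's theorem, the trace takes finitely many values on the monodromy group of $\Lcal_0$. An irreducible linear group with this property is finite, by Burnside's theorem.
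\end{proof}

\subsection{Arbitrary representations}

\begin{proof}[Proof of Theorem 1]
Assume that \eqref{star} holds, and let $\rho$ be a continuous representation which is tame along $D$. Its image has an open normal pro-$\ell$ subgroup. By Lemma \ref{cover} we may pass to the corresponding cover, so that $\rho$ factors through $\Pi$. Hypothesis (i) of Theorem 3 holds by Lemma \ref{fab}. Every representation of $\Pi$ is tame, so hypothesis (ii) holds by Proposition \ref{arith}. Hence $\rho$ has finite image.
\end{proof}

\begin{proof}[Proof of Corollary 1]
By Grothendieck's specialization theorem (\cite{SGA} X.3.9), the maximal pro-$\ell$ quotients of the fundamental groups of the geometric fibers are all isomorphic. So Theorem 1 applies to every fiber over an $\Fp$-point.
\end{proof}

\begin{remark}\
\begin{enumerate}
\item[(a)] For $\ell=2\neq p$, Proposition \ref{arith} gives Theorem 1 for arithmetic representations. The general case follows from the statement of Theorem \ref{dejong} for $\ell=2$.
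\item[(b)] The theorem of \cite{BKT} also allows coefficient fields of positive characteristic. We do not treat these.
\item[(c)] We do not treat base fields transcendental over $\FF_p$. The degree $m$ in Corollary 1 may depend on the fiber, so our argument gives no section on the generic fiber.
\end{enumerate}
\end{remark}

\end{document}
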